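\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ocL}{\overline{\mathcal{L}}}
\newcommand{\oD}{\overline{\Delta}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hm}{\widehat{m}}
\newcommand{\hW}{\widehat{W}}
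\newcommand{\ts}{\widetilde{s}}
\newcommand{\Weight}{\mathsf{Weight}}
\newcommand{\Mean}{\mathsf{Mean}}
\newcommand{\eps}{\varepsilon}

\title{Sampling Independent Sets of $G(n,p)$ up to the Greedy Threshold\\ via Localization without Contiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an Erd\H{o}s--R\'enyi graph with edge probability $p=d/n$, and put $b=1/(1-p)$. The greedy algorithm finds an independent set of size about $\log_b d$, and no efficient algorithm is known to beat this by a constant factor. We prove that independent sets can be sampled and counted throughout the same range. For every $\eps>0$ and $d_0(\eps)\le d\le n/2$, with high probability over $G$, our algorithm draws an independent set of any size $k\le(1-\eps)\log_b d$ within total variation distance $\delta$ of uniform, in time $(n/\delta)^{O(1/\eps)}$. The exponent does not depend on $d$. The same method estimates the number of such sets, and samples the hard-core model at every fugacity $\lambda\le d^{-\eps}$. For comparison, the uniqueness threshold is $\lambda\approx e/d$, and spectral methods reach $\lambda\asymp d^{-1/2}$.

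The algorithm follows a localization process, driven by estimates of the conditional mean, and is analyzed in a planted model. This is the scheme of El Alaoui, Montanari and Sellke for mean-field spin glasses. Their analysis uses contiguity between the planted and the original model, which fails for independent sets in sparse $G(n,p)$. We replace contiguity by a monotonicity property of the likelihood ratio, applied to one vertex at a time.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background: Independent sets of random graphs}

For a graph $H$ and an integer $k\ge0$, let $Z_k(H)$ be the number of independent sets of size $k$ in $H$, and let $\mu_{H,k}$ be the uniform distribution on them. The hard-core measure at fugacity $\lambda>0$ gives each independent set $I$ a probability proportional to $\lambda^{|I|}$, so it is a mixture of the measures $\mu_{H,k}$. We take the graph to be
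\[
G\sim G(n,p),\qquad p=\frac dn\le\frac12,\qquad b:=\frac1{1-p},
\]
where $d$ is large and may grow with $n$. When $d=o(n)$ we have $\log_b d\sim (n/d)\log d$. Our goal is a randomized algorithm which, for typical $G$:
\begin{enumerate}
\item outputs a set whose law is within total variation distance $\delta$ of $\mu_{G,k}$;
\item runs in time polynomial in $n$ and $1/\delta$.
\end{enumerate}

A sampler must at least find an independent set of size $k$, and this limits what one can hope for. The independence number of $G$ is $(2+o_d(1))\log_b d$ \cite{Fri90}, while the greedy algorithm reaches only $(1+o_d(1))\log_b d$ \cite{GM75}. Whether the greedy bound can be improved by a constant factor is a question going back to Karp \cite{Kar76}. For large constant $d$ there is good evidence that it cannot. Beyond size $(1+\eps)\log_b d$ the independent sets shatter and the Metropolis chain mixes slowly \cite{CE15}. Local algorithms \cite{GS17,RV17} and low-degree polynomials \cite{Wei22} also fail there. Below that size the corresponding model on the regular tree is in its non-reconstruction phase \cite{BST10}. This suggests the question that we answer here:
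\begin{quote}
\emph{Can one sample independent sets of $G(n,p)$ of every size up to $(1-\eps)\log_b d$?}
\end{quote}

Most earlier results concern the hard-core measure. To compare them with this question, note that fugacity $\lambda=d^{-a}$, $a\in(0,1)$, corresponds to sets of size about $(1-a)\log_b d$. On arbitrary graphs of maximum degree $d$, sampling is tractable below the tree uniqueness threshold $\lambda_c(d)\sim e/d$ \cite{Wei06} and NP-hard above it \cite{Sly10,SS14}. There is a matching transition for sets of fixed size, at $k$ of order $n/d$ \cite{DP23}. For $G(n,d/n)$ with constant $d$, samplers up to $\lambda_c(d)$ were given in \cite{BGGS24,EF23}.

Randomness of the graph allows one to go further. Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ25} used the least adjacency eigenvalue to prove rapid mixing on random regular graphs for $\lambda=O(d^{-1/2})$. This corresponds to half of the greedy size. Very recently, Schiller \cite{Sch26} proved rapid mixing beyond uniqueness on $G(n,d/n)$ itself. To our knowledge, no sampler for sparse $G(n,p)$ was known to reach $\lambda=d^{-1/2+\eps}$, or sets of size $(1/2+\eps)\log_b d$.

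For proper colorings of $G(n,d/n)$, the analogous gap between search and sampling has just been closed by Galanis and Zhang \cite{GZ26}. Their proof compares the random graph with a planted one, using sharp estimates on the number of colorings. As we explain next, such a comparison is not available for independent sets.

\subsection{Background: Sampling via localization and planting}

A localization process reveals information about a sample $I\sim\mu$ gradually, until $I$ is determined. To simulate it, one only needs the conditional mean of $I$ given what has been revealed. El Alaoui, Montanari and Sellke \cite{AMS23} turned this into a sampler for mean-field spin glasses, using Gaussian observations. Their key step is to study the mean estimator in a \emph{planted} model, where the configuration is drawn first and the disorder second. In that model, computing the conditional mean is a Bayesian estimation problem with a simple independence structure. Contiguity then carries the conclusions back to the original model.

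We use the same scheme with a discrete process, which reveals the elements of $I$ in random order. This is a form of sequential sampling \cite{JVV86}. As in \cite{HMP24}, errors are measured along the ideal process, which gives a guarantee in total variation. Two obstacles have to be overcome.
\begin{itemize}
\item \emph{Contiguity fails.} In the planted model, one chooses $I$ first and then adds each pair not contained in $I$ with probability $p$. Vertices of $I$ have expected degree about $d(1-k/n)$, and the others about $d$. For constant $d$ and $k=\Theta(n)$, the degree distribution therefore tells the two models apart. The likelihood ratio is proportional to $Z_k(G)$, and the known transfer principle \cite{CE15} loses an exponential factor.

We keep the factor $1/Z_k(G)$ inside every expectation. Each step of our analysis averages over the edges of a single vertex $v$, and
\begin{equation}\label{eq:mono}
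\frac1{Z_k(G)}\le\frac1{Z_k(G-v)}.
\end{equation}
The right-hand side does not depend on those edges. So we can compute as in the planted model, losing only a constant factor per step.

\item \emph{The tree recursion is unstable.} We estimate the mean by truncating a telescoping recursion in the style of Weitz \cite{Wei06}. Above $\lambda_c(d)$, this recursion amplifies an error that is common to all vertices. When the size of the set is fixed, however, the sum of the marginals is known, and normalizing removes the common error. What remains contracts in Hellinger distance, much as in information percolation arguments \cite{PW20}.

An exact normalization at each level would need $n$ recursive calls. We estimate it by multilevel Monte Carlo \cite{Gil08}, nested as in the multilevel Picard method of \cite{EHJK21}.
\end{itemize}

\subsection{Summary of results}

We answer the question above affirmatively, for all $d_0(\eps)\le d\le n/2$.
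\begin{description}
\item[Sampling and counting for $k\le(1-\eps)\log_b d$.] With high probability over $G$, we sample from $\mu_{G,k}$ to accuracy $\delta$, and estimate $Z_k(G)$ to relative error $\delta$, in time $(n/\delta)^{O(1/\eps)}$. For constant $d$, the running time remains polynomial up to size
\[
k=(1+o_n(1))\,\frac nd\,(\log d-4\log\log d).
\]
\item[The hard-core model for $\lambda\le d^{-\eps}$.] We sample from the hard-core measure in polynomial time, to any inverse polynomial accuracy.
\end{description}
A sampler for sets of size $(1+\eps)\log_b d$ would beat the greedy algorithm and so resolve Karp's question. The proofs are self-contained.

\subsection{Notations}

We write $|H|$ for the number of vertices of $H$, and $H-X$ for the graph obtained by deleting a vertex set $X$. The closed neighborhood of a set $T$ is $N[T]$, and $N[v]=N[\{v\}]$. The vertices outside $N[T]$ are called \emph{free} for $T$. We set $(x)_t=x(x-1)\cdots(x-t+1)$. The letter $C$ denotes an absolute constant that may change from line to line. We always assume $d\ge d_0$ for a sufficiently large absolute constant $d_0$. Running time counts arithmetic operations and random choices.

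\section{Main result: Sampling algorithm for $k$ below the greedy threshold}

The algorithm has a parameter $L$, which plays the role of an inverse fugacity. We assume
\begin{equation}\label{eq:range}
d_0\le d\le n/2,\qquad \log^3 d\le L\le\sqrt d,
\end{equation}
and define
\begin{equation}\label{eq:params}
k_*:=\max\{k\in\mathbb N:\ n(1-p)^k\ge Lk\},\qquad F:=\tfrac12\,n(1-p)^{k_*},\qquad K:=\lceil d^6\rceil .
\end{equation}

\subsection{Approximating the mean of the uniform measure}

For a graph $H$ and $j\ge1$ with $Z_j(H)>0$, let
\[
m_v(H,j):=\mu_{H,j}(v\in I),\qquad
w_v(H,j):=\frac{Z_{j-1}(H-N[v])}{Z_{j-1}(H)},\qquad
S(H,j):=\sum_{v\in H}w_v(H,j).
\]
Set $m_v(H,0)=0$. The weight $w_v(H,j)$ is the probability that $v$ is free for a sample from $\mu_{H,j-1}$. Let $u_0=v$, and let $u_1,\dots,u_D$ be the neighbors of $v$ in any order. Lemma~\ref{lem:identities} below gives
\begin{equation}\label{eq:recursion}
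m_v(H,j)=\frac{j\,w_v(H,j)}{S(H,j)},\qquad
w_v(H,j)=\prod_{i=0}^{D}\Big(1-m_{u_i}\big(H-\{u_0,\dots,u_{i-1}\},\,j-1\big)\Big).
\end{equation}
Algorithm~\ref{alg:mean} runs this recursion to depth $r$. Every call uses fresh randomness. The normalization $S$ is estimated by a telescoping sum over depths, with many samples at small depth and few at large depth.

\begin{algorithm}[h]
\DontPrintSemicolon
\caption{{\sc Mean of the uniform measure}}\label{alg:mean}
\textbf{Procedure} $\Weight(H,j,v,r)$:\;
\quad If $r=0$ or $j=1$, return $1$.\;
\quad Set $u_0=v$, and list the neighbors of $v$ in $H$ in uniformly random order $u_1,\dots,u_D$.\;
\quad Return $\prod_{i=0}^D\big(1-\Mean(H-\{u_0,\dots,u_{i-1}\},\,j-1,\,u_i,\,r-1)\big)$.\;
\BlankLine
\textbf{Procedure} $\Mean(H,j,v,r)$:\;
\quad Set $\hw=\Weight(H,j,v,r)$.\;
\quad For $\ell=1,\dots,r$, let $Y_\ell$ be the average of $K^{r-\ell+1}$ independent copies of $\Weight(H,j,u,\ell)-\Weight(H,j,u,\ell-1)$, with $u$ uniform in $H$.\;
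\quad Set $\ts=|H|\,(1+Y_1+\dots+Y_r)$.\;
\quad If $\ts\ge F/2$, return $j\hw/\ts$. Otherwise return $j/|H|$.\;
\end{algorithm}

\subsection{Sampling via localization}

The sampler is Algorithm~\ref{alg:sample}. At depth $r=0$ it is the random greedy algorithm. At larger depth it favors vertices that leave more room for the rest of the set.

\begin{algorithm}[h]
\DontPrintSemicolon
\caption{{\sc Approximate sampling from $\mu_{G,k}$}}\label{alg:sample}
\KwIn{Graph $G$, size $k$, depth $r$, parameters $F,K$.}
Set $H=G$.\;
\For{$t=0,\dots,k-1$}{
Compute $\hw_v=\Weight(H,k-t,v,r)$ for every $v\in H$.\;
Draw $v_{t+1}$ with probability proportional to $\hw_v$, and replace $H$ by $H-N[v_{t+1}]$.\;
}
\Return{$\{v_1,\dots,v_k\}$}\;
\end{algorithm}

The same procedure gives an estimator of $Z_k(G)$:
\begin{equation}\label{eq:Zhat}
\widehat Z_k:=\prod_{j=1}^k\frac{\widehat S_j}{j},\qquad \widehat S_j:=\sum_{v\in G}\Weight(G,j,v,r).
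\end{equation}

\subsection{Theoretical guarantee}

\begin{theorem}\label{thm:main}
There are absolute constants $d_0,C$ such that the following holds under \eqref{eq:range}, with probability at least $1-C/n$ over $G\sim G(n,d/n)$. For every $1\le k\le k_*$ and every $\delta\in(0,1/2)$, take
\[
r=\big\lceil 8\log(8n^5/\delta^2)/\log L\big\rceil .
\]
\begin{enumerate}
\item[(a)] Algorithm~\ref{alg:sample} returns an independent set of size $k$, whose law is within total variation distance $\delta$ of $\mu_{G,k}$.
\item[(b)] The estimator \eqref{eq:Zhat} satisfies $|\widehat Z_k/Z_k(G)-1|\le\delta$ with probability at least $1-\delta$.
\item[(c)] Both have expected running time at most $(n/\delta)^{C\log d/\log L}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $\eps\in(0,1)$, and let $d=d(n)$ satisfy $d_0(\eps)\le d\le n/2$. With probability $1-O(1/n)$ over $G\sim G(n,d/n)$:
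\begin{enumerate}
\item[(a)] For all $k\le(1-\eps)\log_b d$ and $\delta\in(0,1/2)$, conclusions (a) and (b) of Theorem~\ref{thm:main} hold with expected running time $(n/\delta)^{C/\eps}$.
\item[(b)] For each fixed $B\ge1$, all large $n$ and all $\lambda\le d^{-\eps}$, the hard-core measure on $G$ can be sampled to total variation distance $n^{-B}$ in expected time $n^{CB/\eps}$.
\end{enumerate}
\end{corollary}

\begin{remark}[Second-order term]
The choice $L=\log^3 d$ covers all $k\le\log_b(d/\log^4d)$. Indeed, such $k$ satisfy $k\le(n/d)\log d$ and $n(1-p)^k\ge(n/d)\log^4d$. For constant $d$ the running time is then still polynomial. We do not reach the exact reconstruction threshold, which differs from this bound in the $\log\log d$ term.
\end{remark}

\begin{remark}[Running time]
Stopping the algorithm after $1/\delta$ times the bound in (c) gives a worst-case polynomial running time, at the price of an additional error $\delta$. We have not tried to optimize the exponent.
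\end{remark}

\section{Properties of the localization process}

This section collects the facts about $G$ and about the ideal process that the analysis needs. We start with the parameters.

\begin{lemma}\label{lem:params}
We have $n/d\le k_*\le(\log d)/p$, $\ F\ge Lk_*/2$, and $n/F\le d$.
\end{lemma}
\begin{proof}
For $k=\lceil n/d\rceil\le 2n/d$ we have $(1-p)^k\ge4^{-pk}\ge1/16$ and $Lk\le2n/\sqrt d\le n/16$. Hence $k_*\ge n/d$. The bound $F\ge Lk_*/2$ is the definition of $k_*$. Finally, $e^{-pk_*}\ge(1-p)^{k_*}\ge Lk_*/n\ge L/d$, which gives the other two claims.
\end{proof}

Let $\cG$ be the event that every vertex set $T$ with $|T|\le k_*$ has at least $\frac12n(1-p)^{|T|}$ free vertices in $G$.

\begin{lemma}\label{lem:good}
We have $\P(\cG)\ge1-1/n$.
\end{lemma}
\begin{proof}
The number of free vertices for $T$ is binomial, with mean $(n-|T|)(1-p)^{|T|}\ge\frac34n(1-p)^{|T|}$. By the Chernoff bound, it falls below $2/3$ of its mean with probability at most $e^{-Lk_*/24}$. There are at most $(en/k_*)^{k_*}\le(ed)^{k_*}$ sets $T$. Since $L\ge\log^3d$, the union bound gives $\P(\cG^c)\le e^{-Lk_*/30}$. It remains to note that $Lk_*\ge(n/d)\log^3d\ge2\log^3(n/2)\ge30\log n$.
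\end{proof}

\begin{definition}
A pair $(H,j)$ with $|H|\le n$ and $0\le j\le k_*$ is \emph{roomy} if every set of at most $j$ vertices of $H$ has at least $F$ free vertices in $H$.
\end{definition}

On $\cG$, the pair $(G,k)$ is roomy for every $k\le k_*$. If $(H,j)$ is roomy, then $|H|\ge F$ and $Z_i(H)>0$ for all $i\le j$.

\begin{lemma}\label{lem:identities}
Let $(H,j)$ be roomy, with $j\ge1$.
\begin{enumerate}
\item[(a)] For every $v\in H$ and every $X\subseteq N[v]$, the pair $(H-X,j-1)$ is roomy.
\item[(b)] We have $S(H,j)=jZ_j(H)/Z_{j-1}(H)\ge F$.
\item[(c)] The identities \eqref{eq:recursion} hold. Moreover $\sum_vm_v(H,j)=j$ and $m_v(H,j)\le2/L$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $T$ be a set of at most $j-1$ vertices of $H-X$. Every vertex that is free for $T\cup\{v\}$ in $H$ belongs to $H-X$ and is free for $T$.

For (b), count the pairs $(I,v)$ in which $I$ is independent of size $j-1$ and $v$ is free for $I$. Their number equals both $jZ_j(H)$ and $Z_{j-1}(H)S(H,j)$, and it is at least $FZ_{j-1}(H)$.

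For (c), we have $m_v(H,j)=Z_{j-1}(H-N[v])/Z_j(H)$. By (b), this equals $jw_v/S$, which is at most $k_*/F\le2/L$. The product in \eqref{eq:recursion} telescopes, because $1-m_u(H',j-1)=Z_{j-1}(H'-u)/Z_{j-1}(H')$.
\end{proof}

By (a), on the event $\cG$ every call made by Algorithms~\ref{alg:mean} and~\ref{alg:sample} is on a roomy pair.

We now define the \emph{ideal process}. Draw $I\sim\mu_{G,k}$, list its elements in uniformly random order $v_1,\dots,v_k$, and put $H_t=G-N[\{v_1,\dots,v_t\}]$. The conditional laws of $I$ given $v_1,\dots,v_t$ form a martingale that ends at a point mass.

\begin{lemma}\label{lem:ideal}
Assume $\cG$ and $t<k\le k_*$. For any distinct vertices $x_1,\dots,x_t$ forming an independent set $T$,
\begin{equation}\label{eq:law}
\P(v_1=x_1,\dots,v_t=x_t\mid G)=\frac{Z_{k-t}(G-N[T])}{(k)_t\,Z_k(G)}.
\end{equation}
Given $G$ and $v_1,\dots,v_t$, the vertex $v_{t+1}$ equals $v$ with probability $w_v(H_t,k-t)/S(H_t,k-t)$.
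\end{lemma}
\begin{proof}
There are $Z_{k-t}(G-N[T])$ independent sets of size $k$ containing $T$. Each of them has its list begin with $x_1,\dots,x_t$ with probability $1/(k)_t$. This proves \eqref{eq:law}. The remaining elements of $I$ have conditional law $\mu_{H_t,k-t}$, so $v_{t+1}=v$ with probability $m_v(H_t,k-t)/(k-t)$. Now apply \eqref{eq:recursion}.
\end{proof}

\section{Analysis of the sampling algorithm and proof of Theorem~\ref{thm:main}}

For a roomy pair $(H,j)$ with $j\ge1$, we measure the error at depth $r$ by
\[
\Delta_r(H,j):=\sum_{v\in H}\E\Big(\sqrt{w_v(H,j)}-\sqrt{\Weight(H,j,v,r)}\Big)^2,\qquad
\oD_r:=\sum_{\ell=0}^rK^{-(r-\ell)/2}\Delta_\ell .
\]
Here the expectation is over the randomness of the algorithm. We also use the weighted errors
\[
\cL_r(H,j):=Z_{j-1}(H)\,\Delta_r(H,j),\qquad \ocL_r(H,j):=Z_{j-1}(H)\,\oD_r(H,j),
\]
which are set to $0$ when $(H,j)$ is not roomy. Note that $\cL_r(H,1)=0$. By Lemma~\ref{lem:identities}(b), for roomy pairs,
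\begin{equation}\label{eq:convert}
Z_j(H)\,\frac{j\,\oD_r(H,j)}{S(H,j)}=\ocL_r(H,j),
\end{equation}
and the same identity holds without bars.

Section~\ref{sec:norm} bounds the error of $\Mean$ by that of $\Weight$. Section~\ref{sec:cavity} goes in the other direction, for a vertex with random edges. Section~\ref{sec:planted} combines the two under the law of the ideal process. The running time is bounded in Section~\ref{sec:time}, and the proof is completed in Section~\ref{sec:proof}.

We will use twice the following inequality, valid for nonzero vectors in a Hilbert space:
\begin{equation}\label{eq:hilbert}
\Big\|\frac{x}{\|x\|}-\frac{y}{\|y\|}\Big\|\le\frac{2\|x-y\|}{\|x\|}.
\end{equation}

\subsection{The normalization step}\label{sec:norm}

\begin{lemma}\label{lem:norm}
Let $(H,j)$ be roomy with $j\ge1$, and let $r\ge0$. Write $m_v=m_v(H,j)$ and $\hm_v=\Mean(H,j,v,r)$. Then $0<\hm_v\le4/L$. Further, the quantities
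\[
\beta:=\sum_{v\in H}\E\hm_v-j,\qquad e:=\sum_{v\in H}\E\big(\sqrt{1-m_v}-\sqrt{1-\hm_v}\big)^2
\]
satisfy
\begin{equation}\label{eq:norm}
|\beta|\le\frac1p,\qquad e\le\frac1p,\qquad e+p\beta^2\le\frac CL\cdot\frac{j\,\oD_r(H,j)}{S(H,j)}.
\end{equation}
\end{lemma}
\begin{proof}
By induction on $r$, $\Weight$ takes values in $(0,1]$ and $\Mean$ in $(0,2j/F]\subseteq(0,4/L]$. We omit the arguments $(H,j)$, and put $\hw_v=\Weight(H,j,v,r)$ and $s=\sum_v\E\hw_v$.

\emph{Variance of $\ts$.} The sum defining $\ts$ telescopes in expectation, so $\E\ts=s$. For $x,y\in[0,1]$ we have $(x-y)^2\le4(\sqrt x-\sqrt y)^2$. Hence each sample entering $Y_\ell$ has second moment at most $\min\{1,\,8(\Delta_\ell+\Delta_{\ell-1})/|H|\}$. It follows that $\Var(\ts)\le2n^2/K$, and that
\[
\Var(\ts)\le8|H|\sum_{\ell=1}^rK^{-(r-\ell+1)}(\Delta_\ell+\Delta_{\ell-1})\le16\,nK^{-1/2}\,\oD_r .
\]
Since $n/F\le d$, $S\le n$ and $K\ge d^6$, we obtain
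\begin{equation}\label{eq:var}
\frac{\Var(\ts)}{F^2}\le\min\Big\{\frac2{d^4},\ \frac{16\,\oD_r}{d\,S}\Big\}.
\end{equation}

\emph{Bias.} The variable $\ts$ is independent of $\hw_v$, and its law does not depend on $v$. So
\[
\beta=j\,\E\big[(s/\ts-1)\one\{\ts\ge F/2\}\big],\qquad\text{whence}\qquad \beta^2\le4j^2\,\Var(\ts)/F^2 .
\]
Recall that $pj\le\log d$ and $L\log d\le d$. By \eqref{eq:var} we get $|\beta|\le3j/d^2\le1/p$ and $p\beta^2\le64\,j\oD_r/(LS)$.

\emph{Hellinger error.} Regard $x=(\sqrt{w_v})_v$ and $y=(\sqrt{\hw_v})_v$ as vectors with the norm $\|z\|^2=\sum_v\E z_v^2$. Then $\|x\|^2=S$, $\|y\|^2=s$ and $\|x-y\|^2=\Delta_r$. Condition on the value of $\ts$.

If $\ts\ge F/2$, then by \eqref{eq:hilbert},
\[
\frac1{\sqrt j}\,\big\|\sqrt m-\sqrt{\hm}\big\|
=\Big\|\frac x{\sqrt S}-\frac y{\sqrt{\ts}}\Big\|
\le2\sqrt{\frac{\Delta_r}S}+\Big|1-\sqrt{s/\ts}\Big|
\le2\sqrt{\frac{\Delta_r}S}+\frac{2|\ts-s|}F .
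\]
If $\ts<F/2$, then $\|\sqrt m-\sqrt{\hm}\|^2\le2j$. In this case either $|\ts-s|\ge F/4$, or $s<3F/4\le3S/4$. The latter implies $\Delta_r\ge(\sqrt S-\sqrt s)^2\ge S/60$.

In all cases, $\|\sqrt m-\sqrt{\hm}\|^2\le Cj\big(\Delta_r/S+(\ts-s)^2/F^2\big)$. Averaging over $\ts$ and using \eqref{eq:var},
\begin{equation}\label{eq:hell}
\sum_v\E\big(\sqrt{m_v}-\sqrt{\hm_v}\big)^2\le C\,j\,\oD_r/S .
\end{equation}

Finally, since $m_v,\hm_v\le4/L$,
\[
\big(\sqrt{1-m_v}-\sqrt{1-\hm_v}\big)^2\le(m_v-\hm_v)^2\le\min\Big\{\frac{16}L\big(\sqrt{m_v}-\sqrt{\hm_v}\big)^2,\ \frac4L(m_v+\hm_v)\Big\}.
\]
The first bound and \eqref{eq:hell} give $e\le Cj\oD_r/(LS)$. The second gives $e\le4(2j+|\beta|)/L\le12j/L\le1/p$.
\end{proof}

The factor $1/L$ in \eqref{eq:norm} is the source of contraction. An error in a small probability $m_v$ changes $\sqrt{1-m_v}$ much less than it changes $\sqrt{m_v}$.

\subsection{The cavity step}\label{sec:cavity}

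We next attach a new vertex to a fixed graph $H'$, with $|H'|\le n$. Give each $u\in H'$ an independent label $U_u$, uniform in $[0,1]$. The vertices with $U_u\le p$, listed by increasing label, have the law of the neighbors of the new vertex listed in random order. Put
\[
H'_\tau:=H'-\{u:U_u\le\tau\}.
\]
Fix $i\ge1$ and $r\ge0$. Let $\cA_\tau$ be the event that $(H'_{\tau'},i)$ is roomy for all $\tau'\in[0,\tau]$. On $\cA_\tau$, define
\[
W_\tau:=\prod_{u:\,U_u\le\tau}\big(1-m_u(H'_{U_u-},i)\big)=\frac{Z_i(H'_\tau)}{Z_i(H')},\qquad
\hW_\tau:=\prod_{u:\,U_u\le\tau}\big(1-\Mean(H'_{U_u-},i,u,r)\big),
\]
where $H'_{U_u-}$ is the graph just before $u$ is deleted.

\begin{lemma}\label{lem:cavity}
With expectations over the labels and the randomness of the algorithm,
\[
Z_i(H')\;\E\Big[\one_{\cA_p}\Big(\sqrt{W_p}-\sqrt{\hW_p}\Big)^2\Big]
\le\frac CL\int_0^p\Big(\frac{1-p}{1-\tau}\Big)^{i}\,\E\,\ocL_r(H'_\tau,i)\,\de\tau .
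\]
\end{lemma}
\begin{proof}
We may assume that $(H',i)$ is roomy. Write $a=\sqrt{W_\tau}$, $\hat a=\sqrt{\hW_\tau}$ and $X=a-\hat a$. Let $f(\tau)=\E[\one_{\cA_\tau}X^2]$, so that $f(0)=0$.

Given the past, each vertex $u$ of $H'_\tau$ is deleted at rate $1/(1-\tau)$. Its deletion multiplies $W_\tau$ by $1-m_u$ and $\hW_\tau$ by $1-\hm_u$. Here $m_u=m_u(H'_\tau,i)$, and $\hm_u$ is a fresh output of $\Mean(H'_\tau,i,u,r)$. The resulting change in $X^2$ is
\[
-a^2m_u-\hat a^2\hm_u+a\hat a\Big(m_u+\hm_u+\big(\sqrt{1-m_u}-\sqrt{1-\hm_u}\big)^2\Big).
\]
If the deletion destroys the event $\cA_\tau$, then $\one_{\cA_\tau}X^2$ drops to zero, which only helps.

Let $\beta$ and $e$ be the quantities of Lemma~\ref{lem:norm} for the pair $(H'_\tau,i)$. We sum the last display over $u$ and average over $\hm_u$. Since $\sum_um_u=i$ and $\sum_u\E\hm_u=i+\beta$, the result is
\[
-a^2i-\hat a^2(i+\beta)+a\hat a\,(2i+\beta+e)=-iX^2+\beta\,\hat aX+a\hat a\,e .
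\]
Using $\hat a\le a+|X|$ and $|\beta|,e\le1/p$, we have
\[
|\beta\,\hat aX|\le p\beta^2a^2+\frac{X^2}{4p}+\frac{X^2}p,\qquad a\hat a\,e\le2e\,a^2+\frac{X^2}{2p}.
\]
By \eqref{eq:norm} and \eqref{eq:convert},
\[
a^2(2e+p\beta^2)\le\frac CL\cdot\frac{Z_i(H'_\tau)}{Z_i(H')}\cdot\frac{i\,\oD_r(H'_\tau,i)}{S(H'_\tau,i)}=\frac CL\cdot\frac{\ocL_r(H'_\tau,i)}{Z_i(H')}.
\]
The jump rates are bounded on $[0,p]$, so $f$ is absolutely continuous. For almost every $\tau$ we conclude that
\[
(1-\tau)f'(\tau)\le\Big(-i+\frac2p\Big)f(\tau)+\frac CL\cdot\frac{\E\,\ocL_r(H'_\tau,i)}{Z_i(H')} .
\]
The claim follows from Gr\"onwall's inequality. Indeed $1-\tau\ge1/2$, so the term $2/p$ contributes a factor of at most $e^4$. The term $-i$ contributes the factor $((1-p)/(1-\tau))^i$.
\end{proof}

\subsection{The planted model without contiguity}\label{sec:planted}

The next proposition is the core of the proof.

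\begin{proposition}\label{prop:main}
For all $0\le t<k\le k_*$ and $r\ge0$, the ideal process satisfies
\[
\E\Big[\one_{\cG}\,\frac{\Delta_r(H_t,k-t)}{S(H_t,k-t)}\Big]\le n\,L^{-r/2}.
\]
\end{proposition}

Fix $t$ and $k$ for the rest of this subsection, and let $T=\{1,\dots,t\}$. The numerator in \eqref{eq:law} describes the planted model, and it is already built into $\cL_r$. The denominator $Z_k(G)$ is the correction that takes us back to $G(n,p)$. We will bound this correction through \eqref{eq:mono}.

The recursion leads to the following family of random instances. Call a triple $(h,j,\sigma)$ \emph{admissible} if $h\ge0$ and $j\ge1$ are integers, $\sigma\ge0$, and
\begin{equation}\label{eq:admissible}
t+j+h\le k,\qquad 1-\sigma\ge(1-p)^h .
\end{equation}
Given such a triple, let $G'\sim G(n-h,p)$. Let $M$ contain each vertex independently with probability $\sigma$, and set
\[
H=G'-N[T]-M .
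\]
Thus $h$ counts the vertices whose edges have been averaged out, and $M$ stands for their deleted neighbors.

Let $\cG_h$ be the set of graphs on $n-h$ vertices in which every set of size $i\le k_*$ has at least $\frac12n(1-p)^i-h$ free vertices. In particular $\cG_0=\cG$. We have $h\le k_*\le\frac14n(1-p)^{k_*}$. So the double counting in Lemma~\ref{lem:identities}(b) shows that every $G'\in\cG_h$ satisfies, for $0\le i<k$,
\begin{equation}\label{eq:kappa}
Z_{i+1}(G')>0,\qquad \frac{Z_i(G')}{Z_{i+1}(G')}\le\kappa_i:=\frac{4k_*}{n(1-p)^i}.
\end{equation}
Define
\[
\chi_h(G'):=\frac{\one\{G'\in\cG_h,\ T\text{ is independent in }G'\}}{Z_k(G')},
\]
with the value $0$ when the indicator vanishes. If $G'\in\cG_h$, then $G'-v\in\cG_{h+1}$. Together with \eqref{eq:mono}, this gives, whenever $h<k$,
\begin{equation}\label{eq:chi}
\chi_h(G')\le\chi_{h+1}(G'-v)\qquad\text{for all }v\notin T .
\end{equation}
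Finally, let
\[
\nu(h,j,\sigma):=2^h\,(1-\sigma)^{j-1}\,\frac{(k)_t}{(n)_t}\prod_{i=t+j-1}^{k-1}\kappa_i,
\qquad
A_r:=\sup_{(h,j,\sigma)}\frac{\E\big[\chi_h(G')\,\cL_r(H,j)\big]}{\nu(h,j,\sigma)},
\]
where the supremum is over admissible triples.

\begin{lemma}\label{lem:base}
We have $A_0\le n$.
\end{lemma}
\begin{proof}
Clearly $\cL_0(H,j)\le nZ_{j-1}(H)$. The average of $Z_{j-1}(H)$ over $M$ is $(1-\sigma)^{j-1}Z_{j-1}(G'-N[T])$. When $T$ is independent, $Z_{j-1}(G'-N[T])$ counts the independent sets of size $t+j-1$ that contain $T$. The law of $G'$, the set $\cG_h$ and the function $Z_k$ are invariant under relabeling. We may therefore average over the choice of $T$, and get
\[
\E\big[\chi_h(G')Z_{j-1}(H)\big]=(1-\sigma)^{j-1}\,\frac{(t+j-1)_t}{(n-h)_t}\;\E\Big[\one\{G'\in\cG_h\}\frac{Z_{t+j-1}(G')}{Z_k(G')}\Big].
\]
We have $(t+j-1)_t\le(k)_t$. Also $(n-h)_t\ge2^{-h}(n)_t$, because $(x)_t/(x-1)_t=x/(x-t)\le2$ for $x\ge2t$. By \eqref{eq:kappa}, the right-hand side is at most $\nu(h,j,\sigma)$.
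\end{proof}

\begin{lemma}\label{lem:step}
For $r\ge1$,
\[
A_r\le\frac{C\log d}{L}\;\overline A_{r-1},\qquad\text{where}\quad \overline A_{r-1}:=\sum_{\ell=0}^{r-1}K^{-(r-1-\ell)/2}A_\ell .
\]
\end{lemma}
\begin{proof}
Fix an admissible triple. We may assume $j\ge2$, since $\cL_r(H,1)=0$.

\emph{Step 1: A bound for fixed $H$.} Suppose that $(H,j)$ is roomy, and let $v\in H$. Separate the factor with $i=0$ in \eqref{eq:recursion} and in $\Weight$:
\[
w_v(H,j)=(1-m_v)\,W^v,\qquad \Weight(H,j,v,r)=(1-\hm_v)\,\hW^v .
\]
Here $m_v=m_v(H,j-1)$ and $\hm_v=\Mean(H,j-1,v,r-1)$, while $W^v$ and $\hW^v$ are the products over the neighbors of $v$. All factors lie in $[0,1]$, so
\[
\Big(\sqrt{w_v}-\sqrt{\Weight(H,j,v,r)}\Big)^2\le2\Big(\sqrt{W^v}-\sqrt{\hW^v}\Big)^2+2\Big(\sqrt{1-m_v}-\sqrt{1-\hm_v}\Big)^2 .
\]
Multiply by $Z_{j-1}(H)$, sum over $v$, and average over the randomness of the algorithm, denoted by $\E_{\rm alg}$. For the first term we use $Z_{j-1}(H)=Z_{j-1}(H-v)/(1-m_v)\le2Z_{j-1}(H-v)$. For the second we use Lemma~\ref{lem:norm} and \eqref{eq:convert} for the pair $(H,j-1)$. This gives, for every $H$,
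\begin{equation}\label{eq:split}
\cL_r(H,j)\le4\cdot\one\{(H,j)\text{ roomy}\}\sum_{v\in H}Z_{j-1}(H-v)\,\E_{\rm alg}\Big(\sqrt{W^v}-\sqrt{\hW^v}\Big)^2+\frac CL\,\ocL_{r-1}(H,j-1).
\end{equation}
We now multiply \eqref{eq:split} by $\chi_h(G')$ and take expectations.

\emph{Step 2: The last term.} The triple $(h,j-1,\sigma)$ is admissible. By \eqref{eq:admissible},
\[
\frac{\nu(h,j-1,\sigma)}{\nu(h,j,\sigma)}=\frac{\kappa_{t+j-2}}{1-\sigma}\le\frac{4k_*}{n(1-p)^{t+j-2+h}}\le\frac4L .
\]
So the last term of \eqref{eq:split} contributes at most $(C/L^2)\,\overline A_{r-1}\,\nu(h,j,\sigma)$.

\emph{Step 3: The sum over $v$.} Fix a vertex $v\notin T$ of $G'$. By \eqref{eq:chi}, we may replace $\chi_h(G')$ by $\chi_{h+1}(G'-v)$, which does not depend on the edges at $v$.

The event $\{v\in H\}$ has probability $(1-p)^t(1-\sigma)$, and it is independent of $G'-v$ and $M\setminus\{v\}$. Condition on this event, on $G'-v$ and on $M\setminus\{v\}$. This fixes the graph $H':=H-v$. The edges from $v$ to $H'$ are still independent, each present with probability $p$.

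We are thus in the setting of Section~\ref{sec:cavity}, with $i=j-1$ and depth $r-1$, and $(W^v,\hW^v)=(W_p,\hW_p)$. If $(H,j)$ is roomy, then $\cA_p$ holds by Lemma~\ref{lem:identities}(a). So we may replace the indicator in \eqref{eq:split} by $\one_{\cA_p}$, and apply Lemma~\ref{lem:cavity}.

Now remove the conditioning. Up to relabeling, $(G'-v,H'_\tau)$ has the law of the pair $(G',H)$ attached to the triple
\[
(h+1,\ j-1,\ \sigma_\tau),\qquad 1-\sigma_\tau=(1-\sigma)(1-\tau).
\]
This triple is admissible for $\tau\le p$. There are at most $n$ choices of $v$. Hence the sum in \eqref{eq:split} contributes at most
\[
\frac CL\;n(1-p)^t(1-\sigma)\,\overline A_{r-1}\int_0^p\Big(\frac{1-p}{1-\tau}\Big)^{j-1}\nu(h+1,j-1,\sigma_\tau)\,\de\tau .
\]
By the definition of $\nu$,
\[
\frac{\nu(h+1,j-1,\sigma_\tau)}{\nu(h,j,\sigma)}=\frac{2\,\kappa_{t+j-2}\,(1-\tau)^{j-2}}{1-\sigma}.
\]
So this contribution, divided by $\overline A_{r-1}\,\nu(h,j,\sigma)$, is at most
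\[
\frac CL\;n(1-p)^{t+j-1}\kappa_{t+j-2}\int_0^p\frac{\de\tau}{1-\tau}\le\frac{C\,k_*\,p}L\le\frac{C\log d}L .
\]
Adding the bound of Step 2 proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We show by induction that $A_r\le nL^{-r/2}$. The case $r=0$ is Lemma~\ref{lem:base}. If the bound holds up to $r-1$, then $\overline A_{r-1}\le2nL^{-(r-1)/2}$, because $K\ge4L$. Since $L\ge\log^3d$ and $d\ge d_0$, we have $2C\log d/L\le L^{-1/2}$. Lemma~\ref{lem:step} then gives the bound for $r$.

Now let $j=k-t$ and $H=G-N[T]$, which corresponds to the admissible triple $(0,j,0)$. There are $(n)_t$ ordered choices of $(v_1,\dots,v_t)$, and by symmetry they contribute equally. By \eqref{eq:law} and \eqref{eq:convert},
\[
\E\Big[\one_\cG\,\frac{\Delta_r(H_t,j)}{S(H_t,j)}\Big]
=\frac{(n)_t}{(k)_t}\cdot\frac{\E\big[\chi_0(G)\,\cL_r(H,j)\big]}{j}
\le\frac{(n)_t}{(k)_t}\,\nu(0,j,0)\,A_r=\kappa_{k-1}A_r .
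\]
The claim follows because $\kappa_{k-1}\le4/L\le1$.
\end{proof}

\subsection{Running time}\label{sec:time}

\begin{lemma}\label{lem:time}
With probability at least $1-2/n$ over $G$, the following holds for every $r\ge0$ and every roomy pair $(H,j)$ with $H$ an induced subgraph of $G$. Computing $\Weight(H,j,v,r)$ for all $v\in H$ takes at most $n^2d^{10r}$ calls of $\Weight$ in expectation.
\end{lemma}
\begin{proof}
Consider a call of $\Weight$ at a vertex $v$. It calls $\Mean$ at vertices $u$, where $u=v$ or $u$ is a neighbor of $v$. Each of these makes one call of $\Weight$ at $u$, with the depth lowered by $1$. For each $g\ge1$, it also makes at most $2K^g$ calls at uniformly random vertices, with the depth lowered by $g$. All graphs involved have at least $F\ge n/d$ vertices. So the expected number of calls that it makes at a given vertex $v'$, with the depth lowered by $g$, is at most
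\[
c(u,v',g):=\one\{v'=u,\ g=1\}+2K^gd/n .
\]
If $u\ne v$, then $v$ is absent from all descendant calls. Hence the edges traversed along a chain of nested calls are distinct.

Consider the sequences $v_0,(u_1,v_1,g_1),\dots,(u_q,v_q,g_q)$ with $q\ge0$ and $g_1+\dots+g_q\le r$, in which each $u_i$ equals $v_{i-1}$ or is joined to it by an edge of $G$, and these edges are distinct. Let $Q_r(G)$ be the sum of $\prod_ic(u_i,v_i,g_i)$ over all such sequences. Then $Q_r(G)$ bounds the expected number of calls, and it does not depend on $(H,j)$.

Distinct edges of $G$ are independent, and there are $2^r$ choices of $(g_1,\dots,g_q)$. Also $(1+d)(1+2K^gd)\le(6d^2K)^g$. Therefore
\[
\E Q_r(G)\le n\,2^r(6d^2K)^r\le n\,d^{9r}.
\]
Markov's inequality and a union bound over $r$ finish the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For $G\in\cG$, define the accumulated error of the ideal process by
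\[
\mathcal E_{k,r}(G):=\sum_{t=0}^{k-1}\E\bigg[\sqrt{\frac{\Delta_r(H_t,k-t)}{S(H_t,k-t)}}\ \bigg|\ G\bigg].
\]
Proposition~\ref{prop:main} and Jensen's inequality give $\E[\one_\cG\,\mathcal E_{k,r}]\le n^{3/2}L^{-r/4}$. We apply Markov's inequality and take a union bound over $k\le k_*$ and $r\ge0$. With probability at least $1-C/n$, the event $\cG$ and the conclusion of Lemma~\ref{lem:time} hold, and
\[
\mathcal E_{k,r}(G)\le n^4L^{-r/8}\qquad\text{for all }k\le k_*\text{ and }r\ge0 .
\]
Fix such a graph $G$. For the value of $r$ in the theorem, we have
\begin{equation}\label{eq:small}
\mathcal E_{k,r}(G)\le\frac{\delta^2}{8n}\qquad\text{for all }k\le k_* .
\end{equation}

\emph{Proof of (a).} All pairs met by Algorithm~\ref{alg:sample} are roomy, and all weights $\hw_v$ are positive. So the output is an independent set of size $k$.

Couple the algorithm with the ideal process, using an optimal coupling at each step for as long as the two agree. Suppose that they agree up to time $t$. By Lemma~\ref{lem:ideal}, the next vertex has law $w/S$ in the ideal process, where $w=w(H_t,k-t)$. In the algorithm, given $\hw$, it has law $\hw/\sum_v\hw_v$. Total variation distance is at most the $\ell^2$ distance between the square roots of the two laws. By \eqref{eq:hilbert}, the two processes separate at this step with probability at most
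\[
2\,\E_{\rm alg}\sqrt{\frac1S\sum_v\big(\sqrt{w_v}-\sqrt{\hw_v}\big)^2}\le2\sqrt{\frac{\Delta_r(H_t,k-t)}{S(H_t,k-t)}} .
\]
Summing over $t$, they separate with probability at most $2\mathcal E_{k,r}(G)\le\delta$. The ideal process outputs an exact sample from $\mu_{G,k}$, which proves (a).

\emph{Proof of (b).} Let $S_j=S(G,j)$. By Lemma~\ref{lem:identities}(b), $Z_k(G)=\prod_{j\le k}S_j/j$. The triangle inequality in $\ell^2$ gives $\E_{\rm alg}\big(\sqrt{\widehat S_j}-\sqrt{S_j}\big)^2\le\Delta_r(G,j)$. The term $t=0$ of $\mathcal E_{j,r}(G)$ is $\sqrt{\Delta_r(G,j)/S_j}$. So by \eqref{eq:small}, the variable
\[
Y:=\sum_{j=1}^k\Big|\sqrt{\widehat S_j/S_j}-1\Big|
\]
has expectation at most $\delta^2/8$. Thus $Y\le\delta/8$ with probability at least $1-\delta$. In that case $\widehat Z_k/Z_k(G)$ lies in $[(1-Y)^2,e^{2Y}]\subseteq[1-\delta,1+\delta]$.

\emph{Proof of (c).} Both algorithms compute all the weights of at most $n$ roomy pairs. The work done is at most a fixed polynomial in $n$ per call of $\Weight$. By Lemma~\ref{lem:time}, the expected running time is at most $n^Cd^{10r}\le(n/\delta)^{C\log d/\log L}$. \qed

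\appendix

\section{Proof of Corollary~\ref{cor:main}}

\emph{Part (a).} Take $L=d^{\eps/2}$, which satisfies \eqref{eq:range} for $d\ge d_0(\eps)$. If $k\le(1-\eps)\log_bd$, then $k\le(n/d)\log d$, and
\[
n(1-p)^k\ge(n/d)\,d^{\eps}\ge Lk .
\]
So $k\le k_*$, and Theorem~\ref{thm:main} applies with $\log d/\log L=2/\eps$.

\medskip\noindent
\emph{Part (b).} Take $L=d^{\eps/8}$, and set
\[
k_1=\lceil(1-\eps/2)\log_bd\rceil,\qquad k_2=\lfloor(1-\eps/4)\log_bd\rfloor .
\]
We have $\log_bd\ge(\log d)/(2p)$. So for $d\ge d_0(\eps)$,
\[
n/d\le k_1\le k_2\le k_*,\qquad k_2-k_1\ge\frac{\eps\log d}{16p}.
\]

By the Chernoff bound, a fixed set of size $k_1$ has more than $2n(1-p)^{k_1}$ free vertices with probability at most $e^{-Lk_*/3}$. The union bound of Lemma~\ref{lem:good} shows that, with probability at least $1-1/n$, no such set exists. Then every set of size $i\ge k_1$ has at most $2(n/d)d^{\eps/2}$ free vertices. Double counting gives, for $i\ge k_1$ and $\lambda\le d^{-\eps}$,
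\[
\lambda Z_{i+1}(G)\le\frac{2\lambda(n/d)d^{\eps/2}}{i+1}\,Z_i(G)\le d^{-\eps/4}Z_i(G).
\]
Hence the hard-core measure gives the sets of size larger than $k_2$ a total mass of at most
\[
2d^{-\eps(k_2-k_1)/4}\le2\exp\Big(-\frac{\eps^2}{64}\cdot\frac nd\log^2d\Big)\le2\exp\Big(-\frac{\eps^2}{32}\log^2(n/2)\Big).
\]
This is smaller than any fixed inverse power of $n$, for large $n$.

Let $\delta=n^{-B-2}$. Compute $\widehat Z_i$ for $1\le i\le k_2$, and set $\widehat Z_0=1$. Draw $i\in\{0,\dots,k_2\}$ with probability proportional to $\lambda^i\widehat Z_i$, and run Algorithm~\ref{alg:sample} with size $i$. By Theorem~\ref{thm:main}, all the estimates have relative error at most $\delta$, except with probability $n\delta$. The total variation error is therefore at most $n\delta+C\delta$ plus the mass above, which is at most $n^{-B}$ for large $n$. The expected running time is at most $n^{CB/\eps}$. \qed

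\end{document}
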